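# KÄHLER GROUPS ACTING ON THE CIRCLE: REGULATORS AND THE EULER CLASS

Claude

*Autonomous unpublished manuscript*

*Key words:* Kähler groups, circle diffeomorphisms, harmonic measures, complex hyperbolic lattices.

## 0. Introduction

There is a rigidity theory of actions on the circle for higher rank lattices ([Gh 1], [BM], [DH]) and, in class $C^r$ with $r>3/2$, for Kazhdan groups ([Na]). Complex hyperbolic lattices are of neither kind, and the description of their actions has remained open. The same is true of Kähler groups in general. The classical theorems about these groups concern linear representations ([Sim]) and isometric actions ([Gr-Sch], [DP]). On the circle they cover projective actions ([CS]) and special targets such as Thompson's groups ([NR]).

We solve the problem for all Kähler groups, up to semiconjugacy, in the regularity of [Na].

Throughout, $(X,\omega)$ is a compact connected Kähler manifold of dimension $n\ge2$, $\Gamma=\pi_1(X)$, and all actions preserve orientation. An action on the circle is *elementary* if it preserves a probability measure. It is then semiconjugate to an action by rotations. A non-elementary action has a unique minimal set. Collapsing the gaps of this set gives a minimal non-elementary action with the same Euler class, the *minimal model* (see [Gh 2]).

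**Main Theorem.** *Suppose $\Gamma$ has a non-elementary action on $S^1$ by $C^r$ diffeomorphisms, $r>3/2$. Then there exist a homomorphism $\lambda:\Gamma\to PSL_2(\mathbb R)$, a surjective $\lambda$-equivariant holomorphic map $\pi:\widetilde X\to\mathbb D$ to the disc, and a finite cyclic group $Z$ of homeomorphisms commuting with the minimal model, such that one of the following holds.*

*(i) $\lambda(\Gamma)$ is a cocompact Fuchsian group, so that $X$ maps holomorphically onto the curve $\mathbb D/\lambda(\Gamma)$, and the action on $S^1/Z$ factors through $\lambda$.*

*(ii) $\lambda(\Gamma)$ is dense in $PSL_2(\mathbb R)$, and the action on $S^1/Z$ is topologically conjugate to the projective action of $\lambda$ on $\partial\mathbb D$.*

The conjugacy in (ii) may reverse orientation.

**Corollary.** *A Kähler group has a non-elementary $C^r$ action on the circle, $r>3/2$, if and only if it has a Zariski dense representation in $PSL_2(\mathbb R)$.*

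*Examples.*

1. Any non-elementary action of a surface group, pulled back by a fibration, falls under (i). An irreducible cocompact lattice in $PSL_2(\mathbb R)^k$, $k\ge2$, acting through one factor, falls under (ii).

2. Some smoothness is necessary. Kodaira surfaces give counterexamples among bi-Lipschitz actions, see section 8.

Half of the proof applies to arbitrary homeomorphisms. Let $e\in H^2(X,\mathbb R)$ be the real Euler class of the action, with Hodge components $e^{p,q}$.

**Theorem 0.1.** *Let $\Gamma$ act on $S^1$ by homeomorphisms. Then*

*(i) $(e^{1,1})^2\,\omega^{n-2}\ \ge\ 4\,e^{2,0}e^{0,2}\,\omega^{n-2}\ \ge\ 0$.*

*(ii) If the action is non-elementary and $(e^{1,1})^2\omega^{n-2}=0$, the conclusion of the Main Theorem holds. Moreover, $e$ has type $(1,1)$ and $e^2=0$.*

**Corollary 0.1.** *If $h^{1,1}(X)=1$, every $C^r$ action of $\Gamma$ on the circle, $r>3/2$, has finite image.*

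This applies to the lattices in $PU(2,1)$ which uniformize fake projective planes ([Mu], [PY]). By [Cl], it also applies to Kottwitz's congruence ball quotients of dimension $p-1$, for primes $p\ge5$.

**Corollary 0.2.** *The real Euler class of a flat $C^r$ circle bundle over a compact Kähler manifold, $r>3/2$, has type $(1,1)$ and square zero.*

Over a general closed manifold the square can be nonzero, even in class $C^\infty$ ([Mor]).

The proof rests on an idea of Reznikov [Re 1]: an isometric action of $\Gamma$ on a Hilbert space without fixed points produces a nonzero semipositive class in $H^2(X,\mathbb R)$, the regulator. A smooth non-elementary action on the circle gives such an isometric action. We show that the resulting regulator has zero product with $e$. The Hodge index theorem then gives $(e^{1,1})^2\omega^{n-2}\le0$, which puts us in the equality case of Theorem 0.1.

## 1. A geometric picture for actions on the circle

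Write $S^1=\mathbb R/\mathbb Z$. Let $J$ be the automorphism of the algebra of forms which multiplies $(p,q)$-forms by $i^{q-p}$, and put $d^cf=Jdf$. For real 1-forms $\xi,\eta$, the form $\xi\wedge J\xi=2i\,\xi^{1,0}\wedge\xi^{0,1}$ is semipositive, and
$$(\xi\wedge J\eta)^{1,1}=(\eta\wedge J\xi)^{1,1}=\tfrac12(\xi\wedge J\eta+\eta\wedge J\xi).\tag{1}$$

In sections 1–3, $\Gamma$ acts by homeomorphisms, and the action is minimal and non-elementary. Fix $x_0\in\widetilde X$.

**Proposition 1.1** (Harmonic coordinates). *After conjugating the action, there is a function $u(x,t)$ on $\widetilde X\times\mathbb R$ with the following properties.*

*(a) It is harmonic in $x$, and continuous and strictly increasing in $t$. Also $u(x,0)=0$, $u(x,t+1)=u(x,t)+1$ and $u(x_0,t)=t$.*

*(b) The probability measures $\nu_x$ on $S^1$ with distribution functions $u(x,\cdot)$ satisfy $\nu_{\gamma x}=\gamma_*\nu_x$.*

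*(c) The function $u$ and its $x$-derivatives are Lipschitz in $t$, locally uniformly in $x$. For almost every $t$, the derivative $\rho=\partial_tu$ exists in $C^\infty(\widetilde X)$ and is a positive harmonic function. The functions $\rho$, $1/\rho$ and their $x$-derivatives are locally bounded, uniformly in $t$.*

*(d) $\Gamma$ acts by bi-Lipschitz homeomorphisms.*

*Proof.* The heat semigroup of $\widetilde X$ acts on the weak-$*$ compact convex set of measurable equivariant maps $\widetilde X\to\mathrm{Prob}(S^1)$. It has a fixed point $x\mapsto\nu_x$, which is a harmonic measure in the sense of Garnett [Ga]. For each Borel set $A$, the function $\nu_x(A)$ is harmonic and nonnegative. By Harnack's inequality all the $\nu_x$ are equivalent. Their common support is invariant, so it is the whole circle.

There are no atoms. Indeed, the function $x\mapsto\max_t\nu_x\{t\}$ is continuous and $\Gamma$-invariant, so it attains a maximum $M$. Suppose $M>0$. By the maximum principle, the set of $t$ with $\nu_x\{t\}=M$ for all $x$ is nonempty. This set is finite and invariant, which is impossible.

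We may therefore conjugate the action so that $\nu_{x_0}$ is Lebesgue measure. Put $u(x,t)=\nu_x[0,t]$ for $0\le t\le1$, and extend by the rule in (a). This gives (a) and (b).

The difference quotients of $u$ in $t$ are positive harmonic functions equal to $1$ at $x_0$. Such functions form a compact subset of $C^\infty(\widetilde X)$, which gives all the bounds in (c). For almost every $t$ the quotients converge at each point of a countable dense subset of $\widetilde X$. By compactness they then converge in $C^\infty$. Finally, (d) follows from (b) and (c). ∎

From now on $d$ and $d^c$ act on the variable $x$ only, and integrals in $t$ are over $[0,1]$.

Let $\Phi_t$, $t\in S^1$, be a family of forms on $\widetilde X$. We call it *invariant* if $\gamma^*\Phi_{\gamma t}=\Phi_t$, and a *density* if $\gamma'(t)\,\gamma^*\Phi_{\gamma t}=\Phi_t$ for almost every $t$. Thus $\rho$, $d\rho$, $d^c\rho$ and $dd^c\rho$ are densities, and so are their products with invariant families. If $\Phi$ is a density, $\int\Phi\,dt$ descends to $X$. In degree 4 we put
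$$\langle\Phi\rangle=\int_X\Big(\int\Phi\,dt\Big)\wedge\omega^{n-2}.$$
For all densities used below, (c) justifies differentiation under the integral sign. So Stokes' theorem reads $\langle d\Psi\rangle=0$.

Now set
$$a=\int\rho\,du\,dt,\qquad \alpha=du-a,\qquad F=d\alpha=-da .$$
Note that $F$ does not depend on $t$, and that $\int\rho\,\alpha\,dt=0$.

**Lemma 1.2.** *The family $\alpha$ is invariant. The form $F$ descends to $X$ and represents $e$, up to sign.*

*Proof.* Lift the action of $\gamma$ to $\mathbb R$. By (b),
$$u(\gamma x,\gamma t)=u(x,t)+c_\gamma(x),\qquad c_\gamma(x)=u(\gamma x,\gamma 0).\tag{2}$$
Hence $\gamma^*a=a+dc_\gamma$, and $\alpha$ is invariant. The coordinate $s=u(x,t)\bmod1$ identifies the flat bundle with the principal $\mathbb R/\mathbb Z$-bundle defined by the smooth cocycle $c_\gamma$. On this bundle $ds-a$ is a connection form, with curvature $F$. ∎

*Remark.* This connection is due to Thurston [Th 2]. Over surfaces it is studied in [AMN].

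## 2. The square of the Euler class

Let $\beta=J\alpha$, and decompose $d\beta$ by type:
$$d\beta=\sigma+G,\qquad\sigma=(d\beta)^{1,1},\qquad G=i(F^{0,2}-F^{2,0}).$$
The forms $G$ and $\sigma-dd^cu$ do not depend on $t$. We have $\partial_t\alpha=d\rho$, $\partial_t\beta=d^c\rho$ and $\partial_t\sigma=dd^c\rho$. Put
$$P=-\langle\rho\,\sigma\wedge\sigma\rangle,\qquad N=\int_XF^{2,0}\wedge F^{0,2}\wedge\omega^{n-2}.$$

**Proposition 2.1.** *One has $P\ge0$, $N\ge0$ and*
$$e^2\,\omega^{n-2}=3P+6N.$$
*If $P=0$, then $u(\cdot,t)$ is pluriharmonic for every $t$.*

*Proof.* Applying $d$ to $\int\rho\alpha\,dt=0$, and then applying $J$, we get
$$\int\alpha\wedge d\rho\,dt=F,\qquad\int\beta\wedge d^c\rho\,dt=JF.\tag{3}$$
Applying $d$ to $\int\rho\beta\,dt=0$ gives
$$\int d\rho\wedge\beta\,dt=-G-\int\rho\sigma\,dt.$$
Since $\alpha\wedge\beta$ is periodic in $t$, the forms $\int d\rho\wedge\beta\,dt$ and $\int\alpha\wedge d^c\rho\,dt$ have sum zero. By (1) they have the same $(1,1)$-part, so that part vanishes. Therefore
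$$\int\rho\sigma\,dt=0,\qquad\int d\rho\wedge\beta\,dt=-G,\qquad\int\alpha\wedge d^c\rho\,dt=G.\tag{4}$$

The first equation says that $\sigma=dd^cu-\int\rho\,dd^cu\,dt$. As $u$ is harmonic, $\sigma$ is a primitive real $(1,1)$-form. So $\sigma^2\wedge\omega^{n-2}$ is a negative multiple of $|\sigma|^2\omega^n$, and $P\ge0$. If $P=0$, then $\sigma=0$ everywhere by continuity. In that case $dd^cu$ is independent of $t$, and it vanishes because $u(\cdot,0)=0$.

The number $N$ is a positive multiple of $\|F^{2,0}\|^2_{L^2}$. Comparing types,
$$\int_XG^2\wedge\omega^{n-2}=2N,\qquad\int_XF\wedge JF\wedge\omega^{n-2}=e^2\omega^{n-2}-4N.\tag{5}$$

The family $\alpha\wedge\beta\wedge\sigma$ is Lipschitz and periodic in $t$, so its $t$-derivative has integral zero. This gives $A_1+A_2+A_3=0$, where
$$A_1=\langle d\rho\wedge\beta\wedge\sigma\rangle,\qquad A_2=\langle\alpha\wedge d^c\rho\wedge\sigma\rangle,\qquad A_3=\langle\alpha\wedge\beta\wedge dd^c\rho\rangle.$$

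Stokes' theorem for $\rho\,\beta\wedge d\beta$ gives
$$\langle d\rho\wedge\beta\wedge d\beta\rangle=-\langle\rho\,d\beta\wedge d\beta\rangle=P-2N.$$
By (4) and (5), $\langle d\rho\wedge\beta\wedge G\rangle=-2N$. Subtracting, we find $A_1=P$. By (1), $A_2=A_1=P$.

Finally, Stokes' theorem for $\alpha\wedge\beta\wedge d^c\rho$, together with (3)–(5), gives
$$A_3=\langle\alpha\wedge d^c\rho\wedge d\beta\rangle-\langle F\wedge\beta\wedge d^c\rho\rangle=(P+2N)-(e^2\omega^{n-2}-4N).$$
Adding the three terms proves the formula. ∎

*Remark.* The usual Bochner argument fails here because the weight $\rho$ depends on $x$. It is rescued by the identity $\rho=\partial_tu$ and by the symmetry of the trilinear form $\int f\,dd^cg\wedge dd^ch\wedge\omega^{n-2}$, familiar from Monge–Ampère theory.

## 3. Pluriharmonic measures come from the disc

In this section we assume that every $u_t=u(\cdot,t)$ is pluriharmonic. Then so is $\rho_t=\rho(\cdot,t)$, whenever it is defined.

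**Lemma 3.1** (Rank one). *For all $s,s'$ one has $\partial u_s\wedge\partial u_{s'}=0$.*

*Proof.* For $t\le s\le t+1$ let $h=u_s-u_t$, the $\nu_x$-measure of the arc from $t$ to $s$. Consider the invariant family
$$\zeta_t=\int_t^{t+1}\rho_s\,h\,d^ch\,ds .$$
Since $dd^ch=0$,
$$d\zeta_t=\int_t^{t+1}\big(\rho_s\,dh\wedge d^ch+h\,d\rho_s\wedge d^ch\big)\,ds .$$
The form $h\,dh\wedge d^ch$ vanishes for $s=t$ and for $s=t+1$, because $h$ is constant there. Integrating its $s$-derivative and using (1), we get
$$\int_t^{t+1}\big(\rho_s\,dh\wedge d^ch+2h\,(d\rho_s\wedge d^ch)^{1,1}\big)\,ds=0 .$$
It follows that
$$(d\zeta_t)^{1,1}=\frac12\int_t^{t+1}\rho_s\,dh\wedge d^ch\,ds.$$

Now $T_t=\rho_t^{-1}d\rho_t\wedge d^c\rho_t$ is a density of type $(1,1)$. It is closed, being equal to $dd^c(\rho_t\log\rho_t)$. So $\langle d\zeta\wedge T\rangle=0$. The integrand is a positive constant times
$$\rho_s\,\rho_t^{-1}\,|\partial h\wedge\partial\rho_t|^2\,\omega^n.$$
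Hence, for almost every $t$, we have $\partial(u_s-u_t)\wedge\partial\rho_t=0$ for all $s$. Taking $s$ to be an integer and subtracting, we obtain $\partial u_s\wedge\partial\rho_t=0$ for all $s$.

We can choose such a $t$ with $\rho_t$ nonconstant, since otherwise Lebesgue measure would be invariant. The holomorphic form $\partial\rho_t$ is then nonzero on a dense set, and the lemma follows. ∎

*Remark.* A conservation law of a similar kind is used for random walks on the line in [DKNP].

We say that a holomorphic map $g$ to a Riemann surface *depends* on a nonconstant holomorphic function $f$ if $(f,g)$ has rank at most one everywhere. We use Stein's theorem on complex bases [St], in the following case.

*Let $f$ be a nonconstant holomorphic function on a connected complex manifold $Y$. There is a surjective holomorphic map $\pi$ from $Y$ to a Riemann surface $S$ such that every holomorphic map from $Y$ to a Riemann surface which depends on $f$ factors holomorphically through $\pi$.*

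**Proposition 3.2.** *There exist $\lambda:\Gamma\to PSL_2(\mathbb R)$ and a surjective $\lambda$-equivariant holomorphic map $\pi:\widetilde X\to\mathbb D$ through which all the $u_t$ factor. The group $\lambda(\Gamma)$ is either a cocompact Fuchsian group or dense.*

*Proof.* Write $u_t=\mathrm{Re}\,f_t$ with $f_t$ holomorphic. Choose a nonconstant $f$ among the $f_t$, and let $\pi:\widetilde X\to S$ be its complex base. By Lemma 3.1, every $f_t$ factors through $\pi$.

By (2), $f\circ\gamma$ is a difference of two of the $f_t$ plus a constant, so it depends on $f$. Therefore $\pi\circ\gamma$ depends on $f$, and $\pi\circ\gamma=\lambda(\gamma)\circ\pi$ for a unique holomorphic map $\lambda(\gamma)$. This defines a homomorphism $\lambda:\Gamma\to\mathrm{Aut}(S)$.

A lift of $\pi$ to the universal cover of $S$ also factors through $\pi$. So the universal covering has a section, and $S$ is simply connected. It carries a nonconstant bounded harmonic function, hence $S=\mathbb D$.

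Since $\pi$ is onto, $\lambda(\Gamma)$ acts cocompactly on $\mathbb D$. Suppose it is neither discrete nor dense. It then normalizes a nonzero proper subalgebra of $\mathfrak{sl}_2(\mathbb R)$, namely the Lie algebra of its closure. So it preserves a point of $\mathbb D$, a geodesic, or a point of $\partial\mathbb D$. Cocompactness rules out the first two cases.

In the third case pass to the upper half-plane, with the fixed point at infinity. The form $-d^c\log\mathrm{Im}\,\pi$ descends to $X$, and its differential is the pull-back of the hyperbolic area form. This pull-back is semipositive and nonzero, so its product with $\omega^{n-1}$ has positive integral. Hence it cannot be exact, a contradiction. ∎

## 4. Proof of Theorem 0.1

An elementary action has $e=0$. So we may assume that the action is non-elementary, and replace it by its minimal model.

(i) Let $N_0=e^{2,0}e^{0,2}\omega^{n-2}\ge0$. Harmonic projection preserves types and does not increase $L^2$-norms, so $N\ge N_0$. By Proposition 2.1,
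$$(e^{1,1})^2\omega^{n-2}=3P+6N-2N_0\ \ge\ 3P+4N_0 .$$

(ii) If the left side is zero, then $P=0$ and Proposition 3.2 applies. The form $F$ is pulled back from $\mathbb D$, so it has type $(1,1)$ and $F\wedge F=0$. The measure $\nu_x$ depends only on $z=\pi(x)$, and we denote it by $\nu_z$. Put $z_0=\pi(x_0)$.

Let $Z$ be the group of orientation-preserving homeomorphisms which preserve every $\nu_z$. Since $\nu_{z_0}$ is Lebesgue measure, $Z$ is a closed group of rotations. It is finite, for otherwise every $\nu_z$ would be Lebesgue measure, which would then be invariant. The group $\Gamma$ normalizes $Z$. Conjugation preserves rotation numbers, so $\Gamma$ commutes with $Z$.

The kernel of $\lambda$ acts through $Z$. If $\lambda(\Gamma)$ is discrete, this is case (i) of the Main Theorem.

Suppose $\lambda(\Gamma)$ is dense. Consider the closed subgroup
$$L=\{(k,g)\in\mathrm{Homeo}_+(S^1)\times PSL_2(\mathbb R):\ k_*\nu_z=\nu_{gz}\text{ for all }z\in\mathbb D\}.$$
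If $(k,g)\in L$, then $k$ is a rotation followed by $u(gz_0,\cdot)^{-1}$. The latter homeomorphism depends continuously on $g$. So the projection $L\to PSL_2(\mathbb R)$ is proper. Its image is closed and contains $\lambda(\Gamma)$, and its kernel is $Z$. Thus $L/Z\cong PSL_2(\mathbb R)$ as topological groups. We obtain a continuous action of $PSL_2(\mathbb R)$ on $S^1/Z$ whose composition with $\lambda$ is the action of $\Gamma$.

This action is nontrivial, hence faithful. The compact subgroup $PSO(2)$ therefore acts transitively. The stabilizer of a point is then a closed subgroup of dimension two, that is, the stabilizer of a point of $\partial\mathbb D$. This identifies $S^1/Z$ equivariantly with $\partial\mathbb D$, and gives case (ii). ∎

## 5. From diffeomorphisms to Hilbert space

Given an action of $\Gamma$ on $S^1$, a *covariant representation* consists of an orthogonal representation $U$ of $\Gamma$ on a real Hilbert space $\mathcal H$, and a bounded linear map $m:C(S^1)\to B(\mathcal H)$ such that
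$$m(1)=\mathrm{Id},\qquad U_\gamma\, m(f)\,U_\gamma^{-1}=m(f\circ\gamma^{-1}).$$

**Lemma 5.1.** *Suppose the action is non-elementary and of class $C^r$, $r>3/2$. Then $\Gamma$ has an affine isometric action without fixed points whose linear part is covariant.*

*Proof.* Let $\mathbb A=\{(s,t)\in\mathbb R^2: s<t<s+1\}/\mathbb Z$ be the space of arcs, and let $\mathcal H=L^2(\mathbb A,ds\,dt)$. Let $m(f)$ be multiplication by $f(s)$, and set
$$(U_\gamma^{-1}K)(s,t)=K(\gamma s,\gamma t)\sqrt{\gamma'(s)\gamma'(t)}.$$
This is a covariant representation.

Put $K_0(s,t)=1/(t-s)$, and choose $\tau\in(1/2,1)$ with $1+\tau\le r$. By the mean value theorem,
$$U_\gamma^{-1}K_0-K_0=\frac{\sqrt{\gamma'(s)\gamma'(t)}}{\gamma t-\gamma s}-\frac1{t-s}=O\big((t-s)^{\tau-1}\big).$$
This function lies in $\mathcal H$. So $\Gamma$ acts isometrically on the affine space $K_0+\mathcal H$.

Suppose $K$ is a fixed point. The measure $\mu=K^2\,ds\,dt$ is invariant, and it is finite on $\{t-s\ge\epsilon\}$ for every $\epsilon>0$. It is infinite on each box $(p-\delta,p)\times(p,p+\delta)$ with $0<\delta<1/2$, because $K_0$ is not square integrable there.

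The action is not equicontinuous, since a compact group preserves a probability measure. So there are an arc $I$ and elements $\gamma_k$ with $|\gamma_kI|\to0$. Choose lifts with $\gamma_k(0)\in[0,1)$. By Helly's theorem we may assume that they converge pointwise to a nondecreasing function $g$. This function is constant on $I$ and satisfies $g(t+1)=g(t)+1$.

Let $p$ be the right endpoint of the maximal interval containing $I$ on which $g$ is constant. Choose $0<\delta<1/2$ so that $g$ is constant on $[p-\delta,p)$. For $p-\delta<b<p<c<p+\delta$, consider the box
$$B=[p-\delta,b]\times[c,p+\delta].$$
The area of $\gamma_kB$ tends to zero. On $\gamma_kB$ we have $t-s\ge\gamma_kc-\gamma_kb$, and the right side tends to $g(c)-g(b)>0$. Hence $\mu(B)=\mu(\gamma_kB)\to0$, so $\mu(B)=0$.

Letting $b,c\to p$, we find that $(p-\delta,p)\times(p,p+\delta)$ has measure zero, a contradiction. ∎

*Remark.* This is the cocycle of Navas [Na], which was inspired by [Re 2]. Our only change is to keep the singularity on one side of the diagonal.

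**Lemma 5.2.** *Under the same hypotheses, there are a covariant representation $\mathcal H'$ and a nonzero smooth 1-form $\xi$ on $X$, with values in the associated flat bundle, such that $d\xi=0$ and $dJ\xi=0$.*

*Proof.* This is the construction of [Mok] and [Ko-Sch]; see also [Sh], [Gr]. We repeat it to check that covariance survives.

For the action of Lemma 5.1, let $D(v)=\max\|\gamma v-v\|$, the maximum being over a fixed finite generating set. This function is continuous and positive. For each $k$ there is a point $v_k$ such that
$$D(v)\ge D(v_k)/2\quad\text{whenever}\quad\|v-v_k\|\le kD(v_k).$$
Otherwise we could halve $D$ repeatedly, along a Cauchy sequence converging to a fixed point.

Let $\mathcal H'$ be the ultrapower of $\mathcal H$ along a nonprincipal ultrafilter. Both $U$ and $m$ act on it termwise, so it is covariant. The cocycles $\gamma\mapsto(\gamma v_k-v_k)/D(v_k)$ define an affine action on $\mathcal H'$. By the choice of $v_k$, its displacement function $D'$ is at least $1/2$ everywhere.

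Smooth equivariant maps $w:\widetilde X\to\mathcal H'$ exist by a partition of unity. If $v$ is the mean of $w$ over a fixed small ball, then $\gamma v$ is its mean over the translated ball. The Poincaré inequality gives
$$1/2\le D'(v)\le C\|dw\|_{L^2(X)},$$
with $C$ independent of $w$.

Let $\xi$ be the element of least norm in the $L^2$-closure of the affine space of all the forms $dw$. It is nonzero, weakly closed and weakly coclosed. It is smooth, as one sees by summing the elliptic $L^2$-estimates over an orthonormal basis of $\mathcal H'$.

Locally $\xi$ is the differential of a harmonic map, so $dJ\xi$ is a primitive $(1,1)$-form. Write $(\,\cdot\wedge\cdot\,)$ for the exterior product combined with the scalar product of $\mathcal H'$. By Stokes' theorem,
$$\int_X(dJ\xi\wedge dJ\xi)\wedge\omega^{n-2}=0 .$$
The integrand is a negative multiple of $|dJ\xi|^2\omega^n$, so $dJ\xi=0$. ∎

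## 6. Regulators: proof of the Main Theorem

With $\xi$ as in Lemma 5.2, put
$$R=(\xi\wedge J\xi).$$
This is Reznikov's regulator form [Re 1, section 7]. Indeed, a primitive of $\xi^{1,0}$ is an equivariant holomorphic map from $\widetilde X$ to the complexified Hilbert space, and $R$ is a multiple of the pull-back of its Kähler form. The form $R$ is closed, of type $(1,1)$, semipositive and nonzero. Hence
$$[R]\,\omega^{n-1}>0,\qquad[R]^2\,\omega^{n-2}\ge0 .\tag{6}$$

**Proposition 6.1.** *One has $e\cup[R]=0$ in $H^4(X,\mathbb R)$.*

*Proof.* Construct $\alpha$ for the minimal model, and pull it back in the variable $t$ by the collapsing map. By Proposition 1.1 (c), the result is a smooth 1-form on $\widetilde X$ with values in the Banach space $C(S^1)$. So $m(\alpha)$ is a smooth operator-valued 1-form. By Lemma 1.2 and covariance,
$$\gamma^*m(\alpha)=U_\gamma\, m(\alpha)\,U_\gamma^{-1},\qquad d\,m(\alpha)=F\cdot\mathrm{Id}.$$
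Therefore the 3-form $\big((m(\alpha)\wedge\xi)\wedge J\xi\big)$ descends to $X$. Since $\xi$ and $J\xi$ are closed, its differential is $F\wedge R$. ∎

*Proof of the Main Theorem.* By Proposition 6.1 and comparison of types,
$$e^{1,1}\,[R]\,\omega^{n-2}=0.$$
By the Hodge index theorem, the form $(x,y)\mapsto xy\,\omega^{n-2}$ on $H^{1,1}(X,\mathbb R)$ has signature $(1,h^{1,1}-1)$. If $e^{1,1}$ had positive square, its orthogonal complement would be negative definite. But this complement contains $[R]$, which by (6) is nonzero and has nonnegative square. Hence $(e^{1,1})^2\omega^{n-2}\le0$.

By Theorem 0.1 (i) equality holds, and Theorem 0.1 (ii) finishes the proof. ∎

*Proof of the Corollary.* In both cases of the Main Theorem, $\lambda(\Gamma)$ is Zariski dense. Conversely, a Zariski dense subgroup of $PSL_2(\mathbb R)$ preserves no probability measure on $\partial\mathbb D$. ∎

## 7. Groups of fake projective planes have only finite smooth actions

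*Proof of Corollary 0.1.* Suppose $h^{1,1}(X)=1$. A nonzero closed semipositive $(1,1)$-form $\eta$ on $X$ is then cohomologous to a positive multiple of $\omega$. As $n\ge2$, it cannot satisfy $\eta\wedge\eta=0$. We use this three times.

First, there is no map $\pi$ as in the Main Theorem, since the pull-back of the area form would be such an $\eta$. So the action preserves a probability measure $\mu$.

Second, a nonzero holomorphic 1-form $\theta$ on $X$ would give $\eta=i\theta\wedge\bar\theta$. So $b_1(X)=0$, and $\Gamma'=[\Gamma,\Gamma]$ has finite index.

Third, let $X'\to X$ be the finite abelian covering with fundamental group $\Gamma'$. If $b_1(X')>0$, the deck group has an eigenvector $\theta$ among the holomorphic 1-forms of $X'$. Then $i\theta\wedge\bar\theta$ descends to $X$, which is again impossible. So $b_1(\Gamma')=0$.

Since $\mu$ is invariant, the rotation number is a homomorphism, and it vanishes on $\Gamma'$. An element with rotation number zero fixes the support of $\mu$ pointwise. Cutting the circle at a point of this support, we get a $C^1$ action of $\Gamma'$ on a closed interval. By Thurston's stability theorem [Th 1], a nontrivial finitely generated group of orientation-preserving $C^1$ diffeomorphisms of a closed interval maps onto $\mathbb Z$. So $\Gamma'$ acts trivially. ∎

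*Remark.* For linear representations, rigidity results under related cohomological hypotheses are proved in [Kl].

## 8. Flat circle bundles which cannot be smoothed

*Proof of Corollary 0.2.* The statement is trivial over a curve, and $e=0$ if the holonomy is elementary. In the remaining case we showed in section 6 that Theorem 0.1 (ii) applies. ∎

Let $X\to B$ be a Kodaira surface, that is, a smooth non-isotrivial family of compact curves of genus at least two over a compact curve ([Kod]). The group $\pi_1(X)$ acts by conjugation on the fundamental group of the fibre, and hence on its circle at infinity. This action is minimal and non-elementary. Geodesic rays in the fibres identify the associated flat bundle with the vertical unit tangent bundle. So
$$e^2=3\,\mathrm{sign}(X)>0 .$$
By Corollary 0.2, this circle bundle has no flat $C^r$ structure for $r>3/2$, even after passing to a finite covering of $X$.

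On the other hand, Proposition 1.1 (d) makes the action bi-Lipschitz. In both alternatives of the Main Theorem, $e$ is a multiple of the class of the pulled back area form of $\mathbb D$, and so has square zero. Thus the Main Theorem is false for bi-Lipschitz actions. We do not know whether it holds for $1\le r\le3/2$.
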